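\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\R{{\mathbf{R}}}
\newcommand\C{{\mathbf{C}}}
\newcommand\E{{\mathbf{E}}}
\newcommand\M{{\mathcal{M}}}
\newcommand\Q{{\mathcal{Q}}}
\newcommand\V{{\mathcal{V}}}
\newcommand\Hc{{\mathcal{H}}}
\newcommand\Nc{{\mathcal{N}}}
\newcommand\He{{\mathrm{He}}}
\newcommand\eps{\varepsilon}

\theoremstyle{plain}
  \newtheorem{theorem}[subsection]{Theorem}
  \newtheorem{proposition}[subsection]{Proposition}
  \newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
  \newtheorem{remark}[subsection]{Remark}

\begin{document}

\title[Blowup for hyperdissipative Navier-Stokes]{Finite time blowup for the unforced hyperdissipative Navier-Stokes equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smooth finite energy solutions to the hyperdissipative Navier-Stokes system
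$$ \partial_t u + (u \cdot \nabla) u = -(-\Delta)^\alpha u - \nabla p, \qquad \nabla \cdot u = 0 $$
on $\R^d$ are global when $\alpha \geq \frac{d+2}{4}$, even if the dissipation is weakened by a logarithm. We show that further into the supercritical range there are smooth compactly supported data which blow up in finite time, with no external force. This happens for every $1 < \alpha \leq 2$ once $d$ is large enough, and also for exponents as large as $(\frac16 - o(1)) d$. In particular, as $d \to \infty$ the threshold $\frac{d+2}{4}$ is optimal up to a factor of $\frac32+o(1)$. In both cases the blowup data are dense in every supercritical Sobolev space.
\end{abstract}

\maketitle

\section{Introduction}

Let $d \geq 3$ and $\alpha > 1$. We study the formation of singularities for the system
\begin{equation}\label{ns}
\begin{split}
\partial_t u + (u \cdot \nabla) u &= -(-\Delta)^\alpha u - \nabla p \\
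\nabla \cdot u &= 0 \\
u(0,x) &= u_0(x)
\end{split}
\end{equation}
on $\R^d$, with $u_0$ in the space $\mathcal D$ of real, smooth, compactly supported, divergence-free vector fields. By the energy method there is a unique $H^\infty$ solution on a maximal interval $[0,T_*(u_0))$. It depends continuously on the data, and if $T_*(u_0)$ is finite then $u$ is unbounded. Throughout the paper we write
$$ s := 2\alpha-1, $$
so that the scaling symmetry is $u \mapsto \lambda^s u(\lambda^{2\alpha} t, \lambda x)$ and the critical Sobolev exponent is $d/2-s$.

Global regularity for $\alpha \geq \frac{d+2}{4}$ goes back to Lions \cite{lions}. Tao \cite{tao} showed that it survives a logarithmic weakening of the critical dissipation, and the stronger form of this conjectured in \cite{tao} was proved by Barbato, Morandin and Romito \cite{bmr}. Below the threshold one has partial regularity \cite{kp}, and global regularity in a range of exponents depending on the data \cite{ch}. In the other direction, blowup is known for dyadic and averaged models \cite{cheskidov}, \cite{tao-avg}. For the true nonlinearity in three dimensions, blowup with a force was obtained for small $\alpha>0$ in \cite{cmz}, and with a smooth force for $\alpha=1$ in \cite{openai} (see also \cite{lr}). Alp\"oge and Buckmaster have announced unforced blowup for $\alpha=1$, $d=3$; see \cite[\S 1.3]{lr}. We know of no earlier blowup result for \eqref{ns} with $\alpha>1$, in any dimension. In particular it does not seem to have been excluded that some fixed exponent, say $\alpha=2$, gives global regularity for all $d$.

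We show here that no fixed exponent does so, and that the dissipation needed grows linearly with $d$. Let us say that \emph{blowup is dense} for $(d,\alpha)$ if for every $u_1 \in \mathcal D$, $0 \leq k < d/2-s$ and $\eps>0$ there is $u_0 \in \mathcal D$ with
$$ \|u_0-u_1\|_{H^k(\R^d)} < \eps, \qquad T_*(u_0) < \eps. $$

\begin{theorem}\label{main}
Let $1 < \alpha \leq 2$. Then blowup is dense for $(d,\alpha)$ whenever $d$ is sufficiently large depending on $\alpha$.
\end{theorem}

\begin{theorem}\label{large}
Let $\Theta$ be the set of $\theta \in (\frac18,\frac16)$ for which $\frac{1-4\theta}{1-6\theta}$ is not an integer power of $\frac{2-4\theta}{1-4\theta}$, and let $K \subset \Theta$ be compact. Then blowup is dense for $(d,\alpha)$ whenever $\alpha/d \in K$ and $d$ is sufficiently large depending on $K$.
\end{theorem}

The set $\Theta$ omits only a sequence tending to $\frac16$; it contains $\frac17$, for instance. Thus the supremum $\alpha_*(d)$ of the exponents for which \eqref{ns} can blow up obeys
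$$ \Big(\frac16 - o(1)\Big) d \leq \alpha_*(d) \leq \frac{d+2}{4} \qquad \text{as } d \to \infty. $$

Both theorems come from a criterion which involves only the stationary equation. An \emph{admissible steady state} is a non-zero divergence-free field $U$, smooth away from the origin and homogeneous of degree $-s$, such that $(-\Delta)^\alpha U + (U \cdot \nabla) U$ is a gradient and
\begin{equation}\label{small}
\int_{\R^d} |\nabla U| |w|^2\ dx \leq \frac14 \| (-\Delta)^{\alpha/2} w \|_{L^2}^2 \qquad \text{for all } w \in H^\alpha(\R^d).
\end{equation}
Matrices are always measured in operator norm.

\begin{theorem}\label{crit}
Let $\alpha>1$ and $d > 6\alpha-2$. If there is an admissible steady state, then blowup is dense for $(d,\alpha)$.
\end{theorem}

The idea is that $U$ is a fixed point of the flow in self-similar variables, and that by \eqref{small} it has only finitely many unstable directions in a norm which is just the energy at high frequencies. This norm is too weak for a well-posedness theory, but it suffices for an energy estimate, and smooth fields are dense in it. If smooth solutions were global, Brouwer's theorem would produce one which stays close to $U$ at all scales, and this is absurd.

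We will verify \eqref{small} using the sharp Hardy inequality of Herbst \cite{herbst}: for $0<\alpha<d/2$,
\begin{equation}\label{hardy}
C_{d,\alpha} \int_{\R^d} \frac{|w|^2}{|x|^{2\alpha}}\ dx \leq \| (-\Delta)^{\alpha/2} w \|_{L^2}^2, \qquad C_{d,\alpha} := 4^\alpha \frac{\Gamma(\frac{d+2\alpha}{4})^2}{\Gamma(\frac{d-2\alpha}{4})^2}.
\end{equation}
The steady states are built by perturbation from $d=\infty$. For Theorem \ref{main} the limiting problem is a Volterra equation, which we solve by bifurcating from an explicit solution that is singular on a subspace. For Theorem \ref{large} it is a Burgers-type equation in one Gaussian variable, in which a single mode dominates.

Several ingredients are borrowed. Blowup near a stable singular steady state was found by Herrero and Vel\'azquez \cite{hv} for the semilinear heat equation, and the topological treatment of unstable modes is standard in that subject (e.g. \cite{bk}). Hardy's inequality was used for the energy stability of singular Navier-Stokes flows in \cite{karch}. Our norm is of the type used in the $I$-method \cite{ckstt}. The dimension is used as a large parameter for the Euler equation in \cite{de}.

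\begin{remark}
We do not reach the threshold $\frac{d+2}{4}$. The condition $\alpha < \frac{d+2}{6}$ says that $U$ has locally finite dissipation, and it matches the blowup range for the dyadic model in \cite{cheskidov}. It excludes $d=3,4$, and to go beyond it one would have to give up steady states. The method also stops at $\alpha=1$, where there are no non-zero homogeneous steady states smooth away from the origin for $d \geq 4$ \cite{sverak}. We have not computed how large $d$ must be. Finally, as Theorem \ref{crit} is proved by contradiction, it says nothing about the shape or stability of the first singularity.
\end{remark}

We write $X \lesssim Y$ for $X \leq CY$. Apart from $s$ and $C_{d,\alpha}$, notation is local to each section.

\section{Proof of Theorem \ref{crit}}

Constants here may depend on $d,\alpha,U$. Let $B(v,w)$ be the Leray projection of $(v \cdot \nabla) w$, so that $(-\Delta)^\alpha U + B(U,U)=0$. Set $N := d^{1/2\alpha}$. Let $\rho(\xi)$ be radial, non-decreasing and smooth away from the origin, equal to a positive multiple of $|\xi|^{(d-1)/2}$ for $|\xi| \leq N$ and to $1$ for $|\xi| \geq 2N$. For $\nu=-1,0,1$, let $X^\nu$ be the Hilbert space of real divergence-free fields with norm
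$$ \|w\|_\nu^2 := (2\pi)^{-d} \int_{\R^d} (1+|\xi|^{2\alpha})^\nu \rho(\xi)^2 |\hat w(\xi)|^2\ d\xi. $$
We write $\langle \cdot, \cdot\rangle$ for the inner product of $X^0$ and for the induced pairing of $X^{-1}$ with $X^1$. \emph{Test fields}, by which we mean those with $\hat \varphi \in C^\infty_c(\R^d \backslash \{0\})$, are dense in each space. Since $\|w\|_0 \leq \|w\|_{L^2}$, the space $\mathcal D$ is dense in $X^0$. By Cauchy-Schwarz,
\begin{equation}\label{low}
\int_{|\xi| \leq 2N} |\hat w|\ d\xi \lesssim \|w\|_0.
\end{equation}
Homogeneity and smoothness give $|\hat U(\xi)| \lesssim |\xi|^{s-d}$. As $s>1/2$ and $d>6\alpha-2$, we conclude that $U \in X^1$.

\begin{lemma}\label{est}
(i) The form $\langle B(U,w)+B(w,U), w' \rangle$ is bounded on $X^1$. It is the sum of a compact form and a form whose value at $w'=w$ is at least $-\frac14 \|w\|_1^2$.

(ii) If $w=v-U$ with $v \in H^\infty$ divergence-free, and $\varphi$ is a test field, then $|\langle B(w,w),w\rangle| \lesssim \|w\|_0^3$ and $|\langle B(w,w),\varphi\rangle| \lesssim_\varphi \|w\|_0^2$.
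\end{lemma}

\begin{proof}
Identify $X^1$ isometrically with a subspace of $L^2(d\xi)$. Both terms in (i) then have kernels bounded by a multiple of
$$ \frac{\rho(\xi)}{\rho(\eta)} \frac{|\xi|\, |\xi-\eta|^{s-d}}{\langle \xi\rangle^\alpha \langle \eta \rangle^\alpha}. $$
Restrict $\xi,\eta$ to dyadic shells, with radii $m \leq M$ in either order. There the kernel $|\xi-\eta|^{s-d}$ is compact with norm $O(M^s (m/M)^{d/2})$, by Young's inequality if $m \sim M$ and by the Hilbert-Schmidt bound otherwise. The weight $\rho(\xi) \langle \xi\rangle^\alpha$ grows by a factor $O((M/m)^{(d-1)/2})$ between the shells. So this piece of the form has norm
$$ O\big( \min(1,M)^{2\alpha} (m/M)^{1/2} \big). $$
Schur's test gives boundedness, with absolutely convergent integrals. The norms with $m \lesssim N$ are summable, so the region $\min(|\xi|,|\eta|) \leq 2N$ contributes a compact form. On the remaining region $\rho=1$. Its contribution at $w'=w$ is $\int (w^h \cdot \nabla) U \cdot w^h$, where $w^h$ is the projection of $w$ to $|\xi|>2N$, because the transport term is antisymmetric. Now (i) follows from \eqref{small}.

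Up to a constant, $\langle B(w,w),w\rangle$ equals
$$ \int_{\xi_1+\xi_2+\xi_3=0} (\hat w(\xi_1) \cdot \xi_2) (\hat w(\xi_2) \cdot \hat w(\xi_3)) \rho(\xi_3)^2, $$
which converges absolutely by the above bounds and the smoothness of $v$. As $\hat w(\xi_1) \cdot \xi_2 = -\hat w(\xi_1) \cdot \xi_3$, we may restrict to $|\xi_2| \leq |\xi_3|$ and replace $\rho(\xi_3)^2$ by $\rho(\xi_3)^2-\rho(\xi_2)^2$. This vanishes unless $|\xi_2| \leq 2N$. If $\xi_i$ is the larger of $\xi_1,\xi_2$, it is $O(\rho(\xi_i)\rho(\xi_3))$. The first bound in (ii) follows from Young's inequality, using \eqref{low} for the smaller frequency. The second holds because $\hat w$ has norm $O(\|w\|_0)$ in $L^1+L^2$.
\end{proof}

Let $T := 1/2\alpha$, and let $u$ be an $H^\infty$ solution on $[0,T]$. For $\tau \geq 0$ put
$$ w(\tau,y) := e^{-s\tau} u\big(T(1-e^{-2\alpha\tau}), e^{-\tau} y\big) - U(y). $$
This never vanishes identically, as $U$ is unbounded, and it solves
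$$ \partial_\tau w + (s + y \cdot \nabla) w + (-\Delta)^\alpha w + B(U,w)+B(w,U) = -B(w,w). $$
Define
\begin{align*}
q(\xi) &:= |\xi|^{2\alpha} + s - \frac d2 + \frac{\xi \cdot \nabla \rho}{\rho}, \qquad \widehat{S\varphi} := \rho^{-1} \Big(\frac d2 + \xi \cdot \nabla\Big)(\rho \hat \varphi), \\
a(w,w') &:= (2\pi)^{-d} \int q \rho^2\, \hat w \cdot \overline{\hat w'}\ d\xi + \langle B(U,w)+B(w,U), w' \rangle, \\
\ell(w,\varphi) &:= a(w,\varphi) + \langle w, S\varphi \rangle.
\end{align*}
The choice of $N$ and $\rho$ ensures that $q \geq \frac12 (1+|\xi|^{2\alpha})$. The function $u-U$ is $C^1$ in time with values in $X^1$. Moving the dilation onto $\rho$ and $\varphi$, differentiating, and using Lemma \ref{est}(ii), we obtain for any test field $\varphi$
\begin{equation}\label{energy}
\begin{split}
\tfrac12 \partial_\tau \|w\|_0^2 &= -a(w,w) + O(\|w\|_0^3), \\
\partial_\tau \langle w,\varphi\rangle &= -\ell(w,\varphi) + O_\varphi(\|w\|_0^2).
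\end{split}
\end{equation}
A finite rank correction turns the energy into an indefinite Lyapunov function.

\begin{lemma}\label{lyap}
There are $\delta,c>0$, finitely many test fields $\varphi_j$ orthonormal in $X^0$, and real numbers $c_j \neq -1$, such that $\Q(w) := \|w\|_0^2 + \sum_j c_j \langle w,\varphi_j\rangle^2$ obeys
$$ a(w,w) + \sum_j c_j \langle w,\varphi_j\rangle \ell(w,\varphi_j) \geq \delta \Q(w) + c \|w\|_1^2 \qquad \text{for all } w \in X^1. $$
\end{lemma}

\begin{proof}
By Lemma \ref{est}(i) and the density of $X^0$ in $X^{-1}$, there are finitely many $f_i \in X^0$ with
\begin{equation}\label{garding}
a(w,w) \geq \tfrac18 \|w\|_1^2 - \sum_i \langle w,f_i\rangle^2.
\end{equation}
Let $Y := \{\psi \in X^1: S\psi \in X^{-1}\}$. On the function $|\xi|^{d/2} \rho \hat\psi$, the operator $S$ is differentiation in $\log |\xi|$. So test fields are dense in $Y$, by truncation and mollification, and $\langle \psi, S\psi\rangle=0$ on $Y$. Define $A: Y \to X^{-1}$ by $\langle w,A\psi\rangle = \ell(w,\psi)$, and let $F := \sum_i \langle \cdot,f_i\rangle f_i$. Then $\langle \psi, (A+F)\psi\rangle \geq \frac18 \|\psi\|_1^2$, so $A+F$ is bounded below. It is also onto: any $w \in X^1$ annihilating its range lies in $Y$, and taking $\psi=w$ gives $w=0$.

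We now restrict $A$ to the domain $\{\psi \in Y: A\psi \in X^0\}$. By the Lumer-Phillips theorem, $-(A+F)$ generates a semigroup on $X^0$ of norm at most $e^{-\tau/8}$. Its finite rank perturbation $e^{-\tau A}$ therefore has essential growth bound at most $-1/8$. Thus the spectrum of $A$ in $\operatorname{Re} z \leq 1/16$ consists of finitely many eigenvalues of finite multiplicity, and if $\delta \in (0,1/16)$ avoids their real parts then $X^0$ is the direct sum of two invariant subspaces as follows \cite[Proposition IV.2.12, Theorem V.3.1]{en}. On the first, $e^{-\tau(A-\delta)}$ decays exponentially as $\tau \to +\infty$. The second is finite-dimensional, and there it decays exponentially as $\tau \to -\infty$.

Let $f$ lie in one of these subspaces and in the domain of $A$, and put $\psi(\tau) := e^{-\tau(A-\delta)} f$. With the appropriate sign,
$$ \langle w,f\rangle^2 = 2 \int_0^{\pm\infty} \langle w,\psi(\tau)\rangle \langle w, (A-\delta)\psi(\tau)\rangle\ d\tau. $$
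Take Riemann sums, and approximate each $\psi(\tau)$ in $Y$ by a test field. We see that $\langle w,f\rangle^2$ is a limit, in the norm of quadratic forms on $X^1$, of finite sums
\begin{equation}\label{sums}
\sum_j c_j \langle w,\varphi_j\rangle \big(\ell(w,\varphi_j) - \delta \langle w,\varphi_j\rangle\big).
\end{equation}
By density this holds for every $f$ in either subspace. Splitting each $f_i$ into its two components, we find a sum \eqref{sums} which is at least $\sum_i \langle w,f_i\rangle^2 - \frac1{32}\|w\|_1^2$. Adding this to \eqref{garding} gives the required inequality. Finally, \eqref{sums} depends only on the tensor $\sum_j c_j \varphi_j \otimes \varphi_j$. We diagonalise this tensor, and then perturb the $c_j$ slightly.
\end{proof}

By \eqref{energy} and Lemma \ref{lyap} there is $\eps_0>0$ such that
\begin{equation}\label{mono}
\partial_\tau \big(e^{2\delta\tau} \Q(w)\big) \leq -c \|w\|_0^2 < 0, \qquad \partial_\tau \|w\|_0^2 \leq C \|w\|_0^2
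\end{equation}
whenever $\|w\|_0 \leq \eps_0$. Let $J := \{j: c_j<-1\}$ and $\pi(w) := (\langle w,\varphi_j\rangle)_{j \in J}$, so that $\Q$ is positive definite on the kernel of $\pi$.

Fix $u_1 \in \mathcal D$ and a small $r>0$. For $z$ in the ball $\{|z| \leq r\}$ of $\R^J$, consider the data
$$ v_z := \lambda^{-s} u_1(\cdot/\lambda) + \tilde U + \sum_{j \in J} z_j \tilde \varphi_j, $$
where $\tilde U, \tilde\varphi_j \in \mathcal D$ approximate $U,\varphi_j$ in $X^0$. The first term has $X^0$ norm $O_{u_1}(\lambda^{1/2-s})$. So we can arrange, for all large $\lambda$, that
$$ \Big\| v_z - U - \sum_{j \in J} z_j \varphi_j \Big\|_0 \leq r^2. $$

Suppose for contradiction that $T_*(v_z)>T$ for every $z$. Let $w_z$ be the corresponding perturbations, and let $\tau(z) \in [0,\infty]$ be the first time at which $\Q(w_z) \leq 0$. Up to that time, and while $\|w_z\|_0 \leq \eps_0$, the first inequality in \eqref{mono} gives $\int \|w_z\|_0^2\ d\tau \lesssim r^2$. The second inequality and a continuity argument then give
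\begin{equation}\label{trap}
\|w_z(\tau)\|_0 \lesssim r \qquad \text{for } 0 \leq \tau \leq \tau(z).
\end{equation}
The solution $u$ is bounded on $[0,T] \times \R^d$, so $w_z(\tau)+U \to 0$ uniformly as $\tau \to \infty$. If $\tau(z)$ were infinite, then pairing \eqref{trap} with test fields would give $\|U\|_0 \lesssim r$, which is false for small $r$. Hence $\tau(z)$ is finite. It is continuous in $z$, by \eqref{trap} and the strict monotonicity in \eqref{mono}.

The map $z \mapsto \pi(w_z(\tau(z)))$ is thus continuous. It never vanishes, since $\Q(w_z) \leq 0$ and $w_z \neq 0$ at time $\tau(z)$; in particular $J$ is non-empty. On the sphere $|z|=r$ we have $\Q(w_z(0))<0$, so $\tau(z)=0$ and the map equals $z+O(r^2)$. This contradicts Brouwer's theorem.

Therefore $T_*(v_z) \leq T$ for some $z$. The field $u_0 := \lambda^s v_z(\lambda \cdot)$ has $T_*(u_0) \leq \lambda^{-2\alpha} T$ and $\|u_0-u_1\|_{H^k} = O_{r,k}(\lambda^{s+k-d/2})$. Taking $\lambda$ large, we obtain the theorem.

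\section{Proof of Theorem \ref{main}}

Fix $1<\alpha\leq 2$. Constants are now independent of $d$.

\subsection{Reduction to infinite dimensions}
Write $d=n_1+n_2$ and $x=(x',x'') \in \R^{n_1} \times \R^{n_2}$, where $n_i/d \to \mu_i \in (0,1)$ as $d \to \infty$. We work with functions of
$$ R_1 := |x'|^2/2, \qquad R_2 := |x''|^2/2 $$
on the closed quadrant minus the origin, and write $R := R_1+R_2$ and $\partial_i := \partial/\partial R_i$. On such functions the Laplacian is $\Delta_{n_1,n_2} := \sum_i (n_i \partial_i + 2R_i \partial_i^2)$. Bochner's relation \cite[Ch. IV, \S 3]{sw} says that
\begin{equation}\label{bochner}
(-\Delta)^{-\gamma}(x'_l f) = x'_l (-\Delta_{n_1+2,n_2})^{-\gamma} f,
\end{equation}
and similarly for $x''$. Given $\psi(R_1,R_2)$ homogeneous of degree $-\alpha$, set
\begin{equation}\label{ansatz}
U := d^\alpha (a_1 x', a_2 x''), \qquad a_1 := \frac{n_2+2R_2\partial_2}{d} \psi, \quad a_2 := -\frac{n_1+2R_1\partial_1}{d} \psi.
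\end{equation}
This field is divergence-free and homogeneous of degree $-s$. Its vorticity is the two-form $d^\alpha \zeta\, \mathrm{d}R_1 \wedge \mathrm{d}R_2$, where
$$ \zeta = \partial_1 a_2 - \partial_2 a_1 = L_d \psi, \qquad L_d := -\tfrac1d \Delta_{n_1+2,n_2+2}. $$
Since $U \cdot \nabla R_i = 2d^\alpha R_i a_i$, we see from \eqref{bochner} that the steady vorticity equation holds if
\begin{equation}\label{fixed}
\zeta = Q_d(\zeta) := -2 L_d^{-\alpha} \big( \partial_1(R_1 a_1 \zeta) + \partial_2(R_2 a_2 \zeta) \big), \qquad \psi = L_d^{-1} \zeta.
\end{equation}
We define the quadratic map $Q_\infty$ in the same way, using $a_1 = \mu_2 \psi$, $a_2 = -\mu_1\psi$ and
$$ L_\infty := -\mu_1 \partial_1 - \mu_2 \partial_2, \qquad L_\infty^{-\gamma} f := \int_0^\infty \frac{r^{\gamma-1}}{\Gamma(\gamma)} f(R_1+\mu_1 r, R_2+\mu_2 r)\ dr. $$
By Euler's identity, the equation $\zeta=Q_\infty(\zeta)$ reads
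\begin{equation}\label{limit}
L_\infty \psi = L_\infty^{-\alpha} (\beta + R_2 \partial_2) L_\infty (\psi^2), \qquad \beta := \mu_1 + 2\alpha\mu_2.
\end{equation}
We are free to choose $\beta \in (1,2\alpha)$.

\begin{proposition}\label{profile}
For some $\beta \in (1,2\alpha)$, equation \eqref{limit} has a non-zero solution $\psi_\infty$ which is homogeneous of degree $-\alpha$ and real analytic on the closed quadrant minus the origin. Moreover, the linearisation of \eqref{limit} at $\psi_\infty$ has no non-zero solution in this class.
\end{proposition}

Let us first deduce the theorem. For smooth $f$ homogeneous of degree $-p$, and a small $\eps>0$, put
$$ [f]_j := \max_{|\nu|=j} \sup R^{p+j} |\partial^\nu f|, \qquad \|f\|_{(m)} := \sum_{j \geq 0} (1+j)^m \frac{\eps^j}{j!} [f]_j. $$
We claim that for fixed $0<\gamma<p$,
\begin{align}
[L_d^{-\gamma} f]_j &\lesssim (1+j)^{-\gamma} [f]_j && \text{uniformly in $j$ and in large $d \leq \infty$}, \label{gain} \\
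[L_d^{-\gamma} f - L_\infty^{-\gamma} f]_j &\leq o(1) [f]_{j+1} && \text{as $d \to \infty$, for each fixed $j$}. \label{conv}
\end{align}
Since $\partial_{x'_l} f = x'_l \partial_1 f$, the relation \eqref{bochner} shows that $\partial^\nu$ commutes with $L_d^{-\gamma}$ at the cost of increasing $n_i$ by $2\nu_i$. In the resulting dimension $d+4+2j$, the positive operator $(-\Delta/d)^{-\gamma}$ maps $R^{-p-j}$ to
$$ \frac{\Gamma(p+j-\gamma)}{\Gamma(p+j)} \cdot \frac{(d/2)^\gamma\, \Gamma(d/2+2-p)}{\Gamma(d/2+2-p+\gamma)}\, R^{\gamma-p-j}. $$
The second fraction is bounded, and is absent when $d=\infty$. This gives \eqref{gain}.

For \eqref{conv}, the same commutation reduces us to $j=0$, with $n_i$ shifted by $O(1)$. We have $L_d^{-\gamma} = \Gamma(\gamma)^{-1} \int_0^\infty r^{\gamma-1} e^{-rL_d}\ dr$ and $e^{-rL_d} f = \E f(R_1(r),R_2(r))$, where $R_i(r)$ is evaluated at $x+\sqrt{2r/d}\, G$ with $G$ a standard Gaussian vector. Computing the mean and variance gives
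$$ \E |R_i(r) - R_i - \mu_i r|^2 = o(1) (R+r)^2. $$
Also $\E R(r)^{-2p-2} \lesssim (R+r)^{-2p-2}$: this expectation is at most $R^{-2p-2}$ by superharmonicity, and at most its value at $x=0$. By the mean value theorem and Cauchy-Schwarz, $|e^{-rL_d}f - e^{-rL_\infty}f| \leq o(1) [f]_1 (R+r)^{-p}$, and \eqref{conv} follows.

The norm $\|\cdot\|_{(0)}$ is submultiplicative, and $\|\partial_i f\|_{(m-1)} \lesssim_\eps \|f\|_{(m)}$. So by \eqref{gain}, the bilinear maps underlying $Q_d$ are uniformly bounded from the norm $\|\cdot\|_{(0)}$ to the norm $\|\cdot\|_{(\alpha-1)}$. Let $\mathcal A$ be the Banach space of functions of degree $-\alpha-1$ with norm $\|\cdot\|_{(0)}$. As $\alpha>1$, the large $j$ contribute uniformly little to $\|Q_d(\zeta)\|_{(0)}$. It follows from \eqref{conv} that $Q_d \to Q_\infty$ in the norm of bilinear maps on $\mathcal A$, and from the Arzel\`a-Ascoli theorem that the derivative of $Q_\infty$ is compact.

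For small $\eps$, the function $\zeta_\infty := L_\infty \psi_\infty$ is a fixed point of $Q_\infty$ in $\mathcal A$. Elements of $\mathcal A$ are analytic, as are their images under $L_\infty^{-1}$. So $1-DQ_\infty(\zeta_\infty)$ is injective by Proposition \ref{profile}, and hence invertible. The contraction mapping theorem now solves \eqref{fixed} for all large $d$, with $\zeta = \zeta_\infty+o(1)$. The field \eqref{ansatz} is then a non-zero steady state, smooth away from the origin, with
$$ |\nabla U(x)| \lesssim d^\alpha |x|^{-2\alpha}. $$
Since $C_{d,\alpha} \sim (d/2)^{2\alpha}$, \eqref{small} follows from \eqref{hardy}, and Theorem \ref{crit} applies. It remains to prove Proposition \ref{profile}.

\subsection{Bifurcation}
Use the coordinates $S := R_1/\mu_1$ and $h := R_2/\mu_2 - S$, in which $L_\infty = -\partial_S$ and $R_2\partial_2 = (S+h)\partial_h$. Write
$$ \psi = \frac{\Gamma(2\alpha)}{\beta\, \Gamma(\alpha)} S^{-\alpha} A(\eta), \qquad \eta := h/S \in [-1,\infty]. $$
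We denote Taylor coefficients at $0$ by subscripts, and rising factorials by $(\cdot)_j$. Comparing coefficients of $h^j$, we find that near $\eta=0$ equation \eqref{limit} is equivalent to
\begin{equation}\label{rec}
A_j = b_j (A^2)_j + e_j (A^2)_{j+1} \qquad (j \geq 0),
\end{equation}
where
$$ b_j := \frac{(\alpha)_j}{(2\alpha)_j} \frac{\beta+j}{\beta}, \qquad e_j := \frac{(\alpha)_j}{(2\alpha)_j} \frac{(j+1)(2\alpha+j+1)}{\beta (2\alpha+j)}. $$
Both sequences are positive and tend to zero. We write \eqref{rec} as $A = (\M_0+\M_1)(A^2)$. In the variable $\xi := \lambda\eta$ it becomes
\begin{equation}\label{scaled}
A = (\M_0 + \lambda \M_1)(A^2).
\end{equation}

The solution $A=1$ is singular at $R_1=0$, and we will perturb it so as to remove the singularity. We have $b_k=1/2$ exactly when $k \geq 2$ and $\beta$ equals
$$ \beta_k := \frac{2k}{(2\alpha)_k/(\alpha)_k - 2}. $$
Note that $\beta_k = \frac{2k}{k-1} / \bar D_k$, where $\bar D_k$ is the mean of $D_i := (2\alpha)_i/(\alpha+1)_i$ over $1 \leq i \leq k-1$. For $1<\alpha\leq 2$ the sequence $D_i$ is increasing, concave and unbounded, and so is its sequence of means. Thus $\beta_k$ decreases to zero, and the gaps $g_k := \beta_k-\beta_{k+1}$ are strictly decreasing.

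Fix $k \geq 2$, and substitute $A=1+\delta W$ with $W_k=-1$ into \eqref{scaled}:
\begin{equation}\label{weq}
W = (\M_0+\lambda\M_1)(2W+\delta W^2).
\end{equation}
We work in the Banach algebra of absolutely convergent power series on $|\xi| \leq 1$. At $\delta=\lambda=0$ we have the solution $(W,\beta) = (-\xi^k,\beta_k)$. The derivative of \eqref{weq} in $(W,\beta)$ is invertible there, because $b_j \neq 1/2$ for $j \neq k$ and $\partial_\beta b_k \neq 0$. As in \cite{cr}, the implicit function theorem gives a solution $(W,\beta)$ holomorphic in small $(\delta,\lambda)$, and real for real parameters.

\begin{lemma}\label{vertical}
One can choose $k$ so that $\alpha \leq \beta_k \leq \alpha+1$ and $\partial_\delta \beta(\delta,\lambda)$ does not vanish identically.
\end{lemma}

\begin{proof}
Call $k$ \emph{bad} if $\beta_k \in [\alpha,\alpha+1]$ and $\partial_\delta\beta \equiv 0$. At $\delta=0$, \eqref{weq} is solved by $\beta=\beta_k$ and a polynomial $W$ of degree $k$, with $W_0 \neq 0$ if $\lambda \neq 0$. So if $k$ is bad then $\beta \equiv \beta_k$. Fixing a small $\lambda \neq 0$ and varying $\delta$, we get solutions of \eqref{rec} with $\beta=\beta_k$ and $|A_j| \leq C^{j+1}$, for which $A_0$ takes all values in a complex disc around $1$.

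On the other hand, for any $z \neq 0$, \eqref{rec} determines a unique formal solution $A(z)$ with $A_0=z$. By induction, $z^{j-1} A_j(z)$ is a polynomial in $z$ of degree at most $j$. By the Cauchy estimates, the exponential bound extends from the disc to any compact subset of $\C \backslash \{0\}$, with a larger $C$. Hence for every $z \neq 0$, the series $\partial_z A(z)$ is a non-zero convergent solution of the equation linearised at $A(z)$.

Let $\beta' := 2\alpha+1-\beta$. On functions of degree $-2\alpha-1$ we have $\beta+R_2\partial_2 = -(\beta'+R_1\partial_1)$. So \eqref{limit} is invariant under exchanging the indices $1,2$ while replacing $(\psi,\beta)$ by $(-\psi,\beta')$. This symmetry takes the solution $A=1$ for $\beta'$ to the solution $A = -\frac{\beta}{\beta'}(1+\eta)^{-\alpha}$ for $\beta$. Taking $z=-\beta/\beta'$, we conclude that the recursion $W_{j+1} = (1-2b_j) W_j/2e_j$ with parameter $\beta'$ has a non-zero convergent solution. Since $b_j,e_j \to 0$, this solution must terminate. Thus
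\begin{equation}\label{reflect}
\text{if $k$ is bad, then } 2\alpha+1-\beta_k = \beta_{k'} \text{ for some } k'.
\end{equation}

A computation gives
$$ \beta_2 = 2+\frac2\alpha, \quad \beta_3 = 1+\frac2\alpha, \quad \beta_4 = \frac{4(\alpha+2)(\alpha+3)}{\alpha(7\alpha+11)}, \quad \beta_5 = \frac{(\alpha+3)(\alpha+4)}{\alpha(3\alpha+5)}, $$
whence $g_3<1/2$ and $g_3+g_4<2/3$. Let $\alpha<2$, so that $\beta_2>\alpha+1$ and $\beta_3>\alpha$, and suppose that the lemma fails. Let $k \geq 3$ be the last index with $\beta_k \geq \alpha$. Then $\beta_k < \alpha+g_k < \alpha+\frac12$, so $k$ is bad and $3 \leq k'<k$. If $k'=k-1$, then $g_{k-1} > 1-2g_k$, which is impossible as $g_3+2g_4<1$. If $k' \leq k-2$, then by \eqref{reflect} the set $\{\beta_{k'},\dots,\beta_k\}$ is symmetric about $\alpha+\frac12$. This forces $g_{k'}=g_{k-1}$, which is also impossible.

For $\alpha=2$ we take $k=2$, so that $\beta_k=3$ and $b_j = \frac{2}{j+2}$, while $e_0,\dots,e_3$ are $\frac5{12},\frac25,\frac7{20},\frac{32}{105}$. For the eigenvalue $1/2$, the operator $\M_0+\M_1$ has the eigenvector $\phi = \eta^2-\frac{12}5\eta+2$, and the left eigenvector $\Lambda(f) = \sum_{j \geq 2} \Lambda_j f_j$ given by $\Lambda_2=1$ and $\Lambda_j = e_{j-1}\Lambda_{j-1}/(\frac12-b_j)$. The latter is defined on all convergent series. If $k$ were bad, differentiating \eqref{weq} at $\delta=0$ would give $\Lambda(\phi^2)=0$. But $\Lambda_3=\frac72$ and $\Lambda_4=\frac{32}5$, so $\Lambda(\phi^2) = \frac{244}{25}-\frac{84}5+\frac{32}5 = -\frac{16}{25}$.
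\end{proof}

Fix this $k$. By analyticity we can fix a small $\delta>0$ such that $\partial_\delta\beta(\delta,\lambda) \neq 0$ for all small $\lambda>0$. Note that $\beta \in (1,2\alpha)$.

For such $\lambda$, let $\M := \M_0+\lambda\M_1$, let $\mathcal K f := f - 2\M(Af)$ be the linearisation of \eqref{scaled}, and let $G := (\partial_\beta \M)(2W+\delta W^2)$. The derivative of \eqref{weq} in $(W,\beta)$ is invertible, so $G$ and the range of $\mathcal K$ span the whole algebra. Differentiating \eqref{scaled} gives $\mathcal K \partial_\delta A = \delta (\partial_\delta \beta) G$, so $\mathcal K$ is onto. On the corresponding algebra of any smaller disc, $\mathcal K$ then has dense range. Being a compact perturbation of the identity, it is invertible there. Thus $\mathcal K$ annihilates no non-zero convergent series, which will give the last assertion of Proposition \ref{profile}.

\subsection{Continuation to the axis}
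The disc $|\xi|<1$ covers $-1 \leq \eta < 1/\lambda$, and we have to continue $A$ to $\eta=\infty$. By the beta integral, \eqref{scaled} is the Volterra equation
\begin{equation}\label{volt}
A(\xi) = \int_0^1 (\sigma(1-\sigma))^{\alpha-2} \Big( \sigma q_0(\sigma) + \frac{\lambda}{\xi} q_1(\sigma) \Big) A(\sigma\xi)^2\ d\sigma,
\end{equation}
where, with $c_\beta := \Gamma(2\alpha)/(\beta\Gamma(\alpha)^2)$,
\begin{align*}
q_0(\sigma) &:= c_\beta \big( (\beta-\alpha)(1-\sigma) + (\alpha-1)\sigma \big), \\
q_1(\sigma) &:= c_\beta \big( \alpha-1 + (3-2\alpha)(1-\sigma) - (2-\tfrac1\alpha)(1-\sigma)^2 \big).
\end{align*}
The kernel is weakly singular. By Picard iteration, the solution extends uniquely along $\xi \geq 1$ for as long as it stays bounded, and it depends continuously on $\lambda$ on compact intervals of existence.

Let $A^0$ be the solution for $\lambda=0$. Its constant term is close to $1$ and equal to its own square, so it is $1$. The next non-zero coefficient must have $b_j=1/2$. Hence $\beta=\beta_k$ and $A^0 = 1-\delta\xi^k+O(\xi^{k+1})$. As $\beta_k \geq \alpha$, the kernel in \eqref{volt} is now a probability density, and so $A^0>0$. For $c>1$, the inequality $A^0(c\xi)<A^0(\xi)$ holds for small $\xi>0$, and by \eqref{volt} there is no first point at which it fails. So $A^0$ is global and decreasing. Its limit at infinity equals its own square, and is therefore zero. (When $\alpha=2$ one has $A^0 = 1/(1+\delta\xi^2)$.)

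For $\xi \geq 1$ and small $\lambda$, the kernel is bounded by a fixed function $\bar\kappa(\sigma)$ of finite integral $M \geq 1$. Choose $\xi_1 \geq 1$ with $A^0(\xi_1) \leq 1/4M$, and then $\xi_2>\xi_1$ with $4\int_0^{\xi_1/\xi_2} \bar\kappa < 1/4M$. Fix $\lambda>0$ so small that $|A| \leq 2$ on $[0,\xi_1]$ and $|A|<1/2M$ on $[\xi_1,\xi_2]$. By \eqref{volt}, the second bound persists for all $\xi \geq \xi_2$. Thus $A$ is global. Also $l := \limsup_{\xi \to \infty} |A|$ obeys $l \leq Ml^2$, so $l=0$.

Treating $\sigma \leq 1/\xi$ separately in \eqref{volt}, we have for $\xi \geq 2$
\begin{equation}\label{decay}
|A(\xi)| \lesssim \xi^{-\alpha} + \int_0^1 \sigma^{\alpha-1} (1-\sigma)^{\alpha-2} A(\sigma\xi)^2\ d\sigma.
\end{equation}
Let $\gamma := 2\alpha/3$ and $Z(\xi) := \sup_{0 \leq \xi' \leq \xi} (\xi')^\gamma |A(\xi')|$. Since $A \to 0$, \eqref{decay} gives $\xi^\gamma |A(\xi)| \leq C + \frac12 Z(\xi)$. So $A = O(\xi^{-\gamma})$. Inserting this back into \eqref{decay} gives $A = O(\xi^{-\alpha})$.

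Up to a constant, the restriction of $\psi$ to the line $h=1$ is $p(S) := S^{-\alpha} A(\lambda/S)$, which we have just shown to be bounded. The substitution $\sigma=S/S'$ turns \eqref{volt} into
$$ p(S) = \int_S^\infty (S'-S)^{\alpha-2} P(S,S') p(S')^2\ dS', $$
where $P(S,S') := S' q_0(S/S') + (S')^2 q_1(S/S')$ is a polynomial. In particular $p$ extends continuously to $S=0$. We also know that $p$ is holomorphic and $O(|S|^{-\alpha})$ for $\operatorname{Re} S > \lambda$. For small complex $z$, consider the equation
\begin{align*}
p_z(S) = {}& \int_S^1 (S'-S)^{\alpha-2} P(S+z,S'+z) p_z(S')^2\ dS' \\
&+ \int_1^\infty (S'-S)^{\alpha-2} P(S+z,S'+z) p(S'+z)^2\ dS'
\end{align*}
in $C([0,1])$. Its linearisation is the identity minus a Volterra operator, hence invertible. So it has a solution which is holomorphic in $z$, with $p_0=p$. By uniqueness, $p_z(S)=p(S+z)$ for small $z \geq 0$. Thus $p$ is real analytic on $[0,\infty)$, including the endpoint.

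We have now defined $\psi_\infty$ as an analytic function on the whole closed quadrant minus the origin. Both sides of \eqref{limit} are analytic by \eqref{gain}, and they agree near $h=0$, so they agree everywhere. An analytic solution of the linearised equation vanishes near $h=0$ by the injectivity of $\mathcal K$, and hence everywhere. This proves Proposition \ref{profile}, and with it Theorem \ref{main}.

\section{Proof of Theorem \ref{large}}

By compactness, it suffices to take a sequence with $d \to \infty$ and $\alpha/d \to \theta \in \Theta$, and to find an admissible steady state for all but finitely many terms. Set
$$ n := d-1, \quad \kappa := \frac{2\theta}{1-2\theta} \in \Big(\frac13,\frac12\Big), \quad b := \sqrt{\frac{2}{1-\kappa}} \in (\sqrt3,2), \quad q := b^{-g}, $$
where $g$ is a large even integer depending only on $\theta$. The hypothesis on $\theta$ says that $\frac{1-\kappa}{1-2\kappa}$ is not a power of $b^2$.

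\subsection{A one-dimensional problem}
We begin with the limiting equation. Give $\R$ the standard Gaussian measure, with variable $z$. Let $\He_k$ be the monic Hermite polynomials, and define $\Nc \He_k := k \He_k$. Put
$$ T(\phi,\chi) := \phi\chi' - \kappa (z\phi-\phi')\chi, \qquad \|\chi\|_* := \|2^{\Nc}\chi\|_{2}. $$
Nelson's inequality $\|\chi\|_4 \leq \|3^{\Nc/2}\chi\|_2$ gives $\|T(\phi,\chi)\|_2 \lesssim \|\phi\|_* \|\chi\|_*$.

\begin{lemma}\label{oned}
If $q$ is small enough, there is a non-zero odd $\phi$ with $\|\phi\|_*<\infty$ and $q^{1-\Nc}\phi + T(\phi,\phi)=0$, for which the following equations have no non-zero solution with $\|\chi\|_*<\infty$.
\begin{itemize}
\item[(I)] $\mu q^{-\Nc}\chi + T(\phi,\chi)=0$, where either $\chi$ is odd and $\mu \geq 3q$, or $\chi$ is even and $\mu \geq 3q^2$.
\item[(II)] $\mu q^{-\Nc}\chi + T(\phi,\chi)+T(\chi,\phi)=0$, where either $\chi$ is odd and $\mu = b^{2i}q$, or $\chi$ is even and $\mu=b^{2i}$, for an integer $i \geq 0$.
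\end{itemize}
\end{lemma}

\begin{proof}
We record the identities
\begin{gather*}
T(z,z) = (1-2\kappa)z - \kappa\He_3, \quad T(z,1) = -\kappa \He_2, \quad T(1,z) = 1-\kappa-\kappa\He_2, \\
T(z,\He_2) = 2-2\kappa + (2-4\kappa)\He_2 - \kappa\He_4.
\end{gather*}
Let $\Pi_k$ be the projection to $\He_k$. As maps from $L^2$ to the space with norm $\|\cdot\|_*$, we have $q^{\Nc-1} = \Pi_1+O(q^2)$ on odd functions and $q^{\Nc} = \Pi_0+O(q^2)$ on even functions. The equation $\phi+\Pi_1 T(\phi,\phi)=0$ has the non-degenerate solution $az$, where $a := -1/(1-2\kappa)<0$. Perturbing it, we obtain $\phi = az+O(q^2)$.

Three of the four cases are similar. Put $\nu := q/\mu$ in the odd cases, and $\nu := 1/\mu$ in the even case of (II), so that $0<\nu \leq 1$. The equation then takes the form $(1+\nu P+O(q^2))\chi=0$, where $P$ has rank one. The non-zero eigenvalue of $P$ is $-1$ in the odd case of (I), $-2$ in the odd case of (II), and $-\frac{1-\kappa}{1-2\kappa}$ in the even case of (II). For the permitted values of $\nu$, the operator $1+\nu P$ is uniformly invertible, so $\chi=0$.

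In the even case of (I), write $\mu=mq^2$ with $m \geq 3$, and $\chi = c_0+c_2\He_2+\chi_4$, where $\chi_4$ contains the higher modes. The higher modes of the equation give $\|\chi_4\|_* \lesssim q^2 (|c_0|+|c_2|)/m$. The $\He_2$ mode gives
$$ (m-2)c_2 - \kappa a c_0 = O(q^2)(|c_0|+|c_2|). $$
Hence $c_0c_2 \leq 0$ and $|c_0| \lesssim m|c_2|$. Since $T(\phi,1)$ has mean zero, the constant mode gives
$$ \mu c_0 + (2-2\kappa) a c_2 = O(q^2)|c_2|. $$
The two terms on the left cannot have opposite signs. So $c_2=0$, and then $\chi=0$.
\end{proof}

We now fix $g$ so that the lemma applies, and allow constants to depend on $g$ and $\theta$.

\subsection{The equation on the sphere}
Let $\Sigma \subset \R^d$ be the sphere of radius $\sqrt n$, with its probability measure. From now on $\nabla$, $\delta := -\operatorname{div}$ and $\Delta$ refer to $\Sigma$, and $D$ denotes differentiation of Cartesian components along $\Sigma$. On harmonics of degree $j$, $-\Delta$ has the eigenvalue $j(j+n-1)/n$, which is at most $j^2$ and tends to $j$. The square-integrable tangent fields are the orthogonal sum of spaces $\V_j$, $j \geq 0$. Here $\V_j$ is spanned by the divergence-free fields whose components are harmonics of degree $j$, and the gradients of harmonics of degree $j+1$.

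Write $x=r\omega$ with $|\omega|=1$. For a harmonic $Y$ of degree $j$, the Fourier transform formula in \cite[Ch. IV, \S 4]{sw} shows that the fractional Laplacian maps $r^{-s}Y$ to $h_j r^{-s-2\alpha} Y$, where
$$ h_j := 4^\alpha \frac{\Gamma(\frac{j+s}2+\alpha)\, \Gamma(\frac{j+d-s}2)}{\Gamma(\frac{j+s}2)\, \Gamma(\frac{j+d-s}2-\alpha)}. $$
By Stirling's formula, $h_j/h_0 \to b^j$ for fixed $j$. To a tangent field $V$ on $\Sigma$ we associate the divergence-free field
\begin{equation}\label{lift}
U := b^{2g-1} h_0\, r^{-s} \Big( \frac{V}{\sqrt n} + \frac{\delta V}{n-s}\, \omega \Big),
\end{equation}
where $V$ and $\delta V$ are evaluated at $\sqrt n \omega$. We claim that $U$ is a steady state if
\begin{equation}\label{sphere}
\Hc V + Q(V,V) = 0,
\end{equation}
where
\begin{align*}
Q(V,W) := {}& \nabla_V W - \frac{s-1}{n-s} (\delta V) W \\
&+ \frac1{2s} \nabla \Big( \frac{n}{n-s} V \cdot \nabla \delta W - \frac{ns}{(n-s)^2} \delta V\, \delta W - V \cdot W \Big).
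\end{align*}
Here $\Hc$ multiplies the divergence-free part of $\V_j$ by $b^{1-2g}h_j/h_0$, and the gradient part by this number times $(1+\frac{j+1}{n-s})(1+\frac{j+1}{2s})$.

To check this, let $\nabla'$ be the derivative on the unit sphere and $v$ a tangent field there. A field $r^{-2s-1}(v+f\omega)$ is a gradient exactly when $v+\frac1{2s}\nabla' f=0$. The convective derivative of $r^{-s}(v+f\omega)$ along itself is
$$ r^{-2s-1} \big( \nabla'_v v + (1-s) f v + (v \cdot \nabla' f - sf^2 - |v|^2)\omega \big), $$
which gives $Q$. If $Y$ has degree $l$, then the divergence-free field with tangential part $r^{-s}\nabla' Y$ equals $(1+\frac{l}{n-s}) r^{-s}(\nabla' Y + lY\omega)$ modulo gradients. The components of $\nabla' Y+lY\omega$ are harmonics of degree $l-1$, which gives $\Hc$.

We measure $V = \sum_j V_j$, $V_j \in \V_j$, in the norms
\begin{gather*}
\|V\|_{E_0}^2 := \sum_j (1+j)^{-2}\|V_j\|_2^2, \qquad \|V\|_{E_1} := \|\Hc V\|_{E_0}, \\
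\|V\|_\sharp := \|V\|_4 + \|DV\|_4 + \|\delta V\|_4 + \|\nabla\delta V\|_4.
\end{gather*}
Since $\|\nabla f\|_{E_0} \leq \|f\|_2$, we have
\begin{equation}\label{bilinear}
\|Q(V,W)\|_{E_0} \lesssim \|V\|_\sharp \|W\|_\sharp,
\end{equation}
and $Q(V,W)$ differs from $\nabla_V W - \kappa(\delta V)W$ by $o(1)\|V\|_\sharp\|W\|_\sharp$ in $E_0$.

Beckner's form of the sharp Hardy-Littlewood-Sobolev inequality \cite{beckner} gives, for polynomials $P$ of degree at most $j$ on $\Sigma$,
\begin{equation}\label{beck}
\|P\|_4^2 \leq \gamma_j \|P\|_2^2, \qquad \gamma_j := \prod_{i=0}^{j-1} \frac{i+3n/4}{i+n/4}.
\end{equation}
By Minkowski's inequality this also holds for vector-valued $P$. As $\theta>1/8$, there is $c>0$ such that, for large $d$,
$$ \frac{h_{j+2}}{h_j} = \Big(1+\frac{2\alpha}{j+s}\Big)\Big(1+\frac{2\alpha}{j+d+1-4\alpha}\Big) \geq \frac{j+3n/4+cn}{j+n/4}. $$
This exceeds $(\gamma_{j+2}/\gamma_j)^{1/2}$ by a factor of at least $1+\frac{cn}{j+n} \geq 1+\frac{10}{j+10/c}$. Therefore $h_j/h_0 \gtrsim (1+j)^5\gamma_j^{1/2}$. For $V \in \V_j$, the four quantities in $\|V\|_\sharp$ are polynomials of degree at most $j+3$, with $L^2$ norm $O((1+j)^2\|V\|_2)$. We conclude that
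\begin{equation}\label{embed}
\|V_j\|_\sharp \lesssim (1+j)^{-2} \|V_j\|_{E_1}.
\end{equation}
In particular, $Q: E_1 \times E_1 \to E_0$ is bounded uniformly in $d$, and is compact in each variable.

\subsection{An approximate solution}
Write $\R^d$ as $\C^N$ or $\C^N \times \R$, with complex coordinates $y_1,\dots,y_N$, and set
$$ F := c_d \sum_{i=1}^N \operatorname{Re} (y_i^g), \qquad e := \frac1g \nabla F, \qquad \partial := \nabla_e. $$
We choose $c_d>0$ so that $\|F\|_2=1$. The coordinates on $\Sigma$ have asymptotically Gaussian moments, so $c_d$ is comparable to $N^{-1/2}$.

Consider the group generated by the permutations of the $y_i$, the conjugation of one $y_i$, the rotation of one $y_i$ by $2\pi/g$, the reflection of the real coordinate, and the rotation of all the $y_i$ by $\pi/g$. It preserves $F$ up to sign. We say that a function or field has \emph{type} $+$ if it is invariant, and \emph{type} $-$ if it changes sign as $F$ does. Inspecting monomials, we find:
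\begin{itemize}
\item[($*$)] Homogeneous polynomials of either type have even degree, and homogeneous polynomial fields have odd degree. In type $-$, these degrees are at least $g$ and $g-1$ respectively, and the only fields of degree $g-1$ are the multiples of the Euclidean gradient of $F$.
\end{itemize}
We restrict $E_0$ and $E_1$ to fields of type $+$.

A sequence of polynomial functions or fields on $\Sigma$ will be called \emph{bounded} if its degree and $L^2$ norm are bounded in $d$. We write $P \approx P'$ if $\|P-P'\|_2 \to 0$. By \eqref{beck}, bounded sequences and the relation $\approx$ between them are preserved by products and derivatives. We say that $P$ has \emph{order} $j$ if $-\Delta P \approx jP$, componentwise. For functions this means being within $o(1)$ of a harmonic of degree $j$. For tangent fields it means being within $o(1)$ of $\V_j$, because the Euclidean gradient of a bounded harmonic has normal component $O(n^{-1/2})$ in $L^2$. Thus $\nabla$ lowers the order of a function by one, and $\delta$ raises the order of a field by one.

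The Euclidean Hessian of $F$ is block diagonal, with norm $O(N^{-1/2}\max_i |y_i|^{g-2})$. Hence the operator norm of $De$ is $O(N^{-1/4})$ in $L^4$. (It is well known that such a bound makes $F$ nearly Gaussian; see \cite{chatterjee}.) By the Poincar\'e inequality, $|e|^2 \approx 1/g$. Also $\delta e \approx F$. So
$$ \partial F \approx 1, \qquad \partial e \approx 0, \qquad \partial^* P \approx FP - \partial P. $$
The identity $\Delta(Pe) = (\Delta P)e + P\Delta e + 2D_{\nabla P}e$ shows that multiplication by $e$ raises the order of a function by $g-1$. By duality, the dot product with $e$ lowers the order of a field by $g-1$. So on functions, $\partial$ lowers the order by $g$, and $\partial^* P = \delta(Pe)$ raises it by $g$. Since this holds for all bounded sequences, the errors are small in operator norm on each space of harmonics. We may therefore apply it componentwise. As $\nabla_e W \approx D_e W$, the same statement holds for tangent fields.

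Call a bounded sequence $Z$ \emph{primitive} if it has a type, has some order $j$, and obeys $\partial Z \approx 0$. For a fixed polynomial $P$ of one variable we then have
$$ \partial(P(F)Z) \approx P'(F)Z, \qquad \partial^*(P(F)Z) \approx (zP-P')(F)Z. $$
By induction,
\begin{equation}\label{ladder}
\He_k(F)Z \text{ has order } j+kg, \qquad \|\He_k(F)Z\|_2^2 = k!\|Z\|_2^2+o(1).
\end{equation}

The field $e$ is primitive of order $g-1$. So for a fixed odd polynomial $P$,
$$ \Hc(P(F)e) \approx (q^{1-\Nc}P)(F)e, \qquad Q(P(F)e,P(F)e) \approx T(P,P)(F)e. $$
Let $\phi_M$ be the truncation of the Hermite series of $\phi$ to degree $M$, and let $V^M := \phi_M(F)e$, which has type $+$. As $M \to \infty$ we have $\|\phi_M-\phi\|_* \to 0$, and $q^{1-\Nc}\phi_M \to -T(\phi,\phi)$ in $L^2$. So if $M(d) \to \infty$ slowly enough, then $\bar V := V^{M(d)}$ has $E_1$ norm comparable to $1$, and
\begin{equation}\label{approx}
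\|\Hc \bar V+Q(\bar V,\bar V)\|_{E_0} \to 0, \qquad \lim_{M \to \infty} \limsup_{d \to \infty} \|\bar V-V^M\|_{E_1} = 0.
\end{equation}

\begin{lemma}\label{invert}
Let $\mathcal B W := Q(\bar V,W)+Q(W,\bar V)$. For large $d$, the operator $\Hc+\mathcal B: E_1 \to E_0$ has a uniformly bounded inverse.
\end{lemma}

\begin{proof}
Since $\mathcal B$ is compact, a uniform lower bound suffices. Suppose that along a subsequence $\|W\|_{E_1}=1$ and $\|(\Hc+\mathcal B)W\|_{E_0} \to 0$. We will show that $W_j \approx 0$ for each $j$. Then \eqref{bilinear} and \eqref{embed} give $\mathcal B W \to 0$, a contradiction.

Up to $o(1)$, $W_j$ is a finite sum of fields $\He_k(F)Z$ with $Z$ primitive. Indeed, $\partial^{k+1}W_j \approx 0$ for some $k$. Then $Z := \partial^k W_j/k!$ is primitive and $\partial^k(W_j-\He_k(F)Z) \approx 0$, so we can induct on $k$. Next, if $Z$ is primitive then so is $\zeta := g\, e \cdot Z$, and $e \cdot (Z-\zeta e) \approx 0$. As $\|W_j\|_2^2 = \langle W,W_j\rangle$, it is enough to prove that
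\begin{equation}\label{goal}
\langle W,\He_k(F)Z\rangle \to 0 \qquad \text{for all } k
\end{equation}
when $Z$ is primitive and either (I) $\zeta \approx 0$, or (II) $Z \approx \zeta e$. The brackets now denote the inner product of $L^2(\Sigma)$.

Let $Z$ have order $j$. After passing to a subsequence we may assume that $\|Z\|_2 \gtrsim 1$, and that the quantities in \eqref{goal} have limits $c_k$. By \eqref{ladder} and $\|W\|_{E_1}=1$ we have $|c_k| \lesssim_Z (1+k) q^k \sqrt{k!}$. So $\chi := \sum_k c_k\He_k/k!$ has $\|\chi\|_*<\infty$, and $\langle W,P(F)Z\rangle \to \int \chi P$ for each polynomial $P$. The function $\chi$ is even if $Z$ has type $+$, and odd if $Z$ has type $-$.

We test the equation against $P(F)Z$. The term $\Hc W$ contributes $\int \chi\, \mu q^{-\Nc}P$ in the limit, where $\mu := b^{j+1}q^2$. Using $\|W\|_\sharp \lesssim 1$ and integrating by parts, we see that $Q(V^M,W)+Q(W,V^M)$ contributes, up to $o(1)$, the inner product of $W$ with
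\begin{multline}\label{test}
\big(z\phi_M P-(\phi_M P)'-\kappa(z\phi_M-\phi_M')P\big)(F)\, Z \\
+ \big(\phi_M' P-\kappa(\phi_M P)'\big)(F)\, \zeta e - \frac\kappa g (\phi_M P)(F)\, \nabla\zeta.
\end{multline}
We let $d \to \infty$ and then $M \to \infty$, using \eqref{approx}.

In case (I) only the first term survives, and $\chi$ solves equation (I) of Lemma \ref{oned}. By ($*$), $j$ is odd, so $\mu \geq 3q^2$. If $Z$ has type $-$, then ($*$) and $e \cdot Z \approx 0$ give $j \geq g+1$, so $\mu \geq 3q$. Hence $\chi=0$.

In case (II), we have $e \cdot \nabla\zeta = \partial\zeta \approx 0$ and $\partial\nabla\zeta = \nabla\partial\zeta-\nabla_{\nabla\zeta}e \approx 0$. Thus $\nabla\zeta$ falls under case (I), and the last term of \eqref{test} contributes nothing. So $\chi$ solves equation (II) of Lemma \ref{oned}. By ($*$), the order $l=j-g+1$ of $\zeta$ is even and non-negative, and $\mu = b^l q$. If $\chi$ is even then $\zeta$ has type $-$, so $l \geq g$ and $\mu=b^{l-g}$. Again $\chi=0$, and \eqref{goal} follows.
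\end{proof}

\subsection{Conclusion}
By \eqref{approx}, Lemma \ref{invert} and the contraction mapping theorem, \eqref{sphere} has a non-zero solution $V=\bar V+o(1)$ in $E_1$ for all large $d$.

This solution is smooth. Indeed, for fixed $d$ the operator $\Hc^{-1}$ gains $2\alpha$ derivatives, so $V \in H^{2\alpha-1}(\Sigma)$. If $V \in H^m$ with $m \geq 2\alpha-1$, then the Sobolev product rule gives $Q(V,V) \in H^{m'}$ for all $m' < \min(m-3,\, 2m-5-n/2)$. As $4\alpha-n/2 \to \infty$, this gives $V \in H^{m+1}$, and we iterate. So \eqref{lift} defines a steady state which is smooth away from the origin. Its Euclidean gradient is bounded by $r^{-2\alpha}G(\omega)$, where $\|G\|_4 \lesssim \sqrt d\, h_0$.

It remains to check \eqref{small}. We have the inequality (cf. \cite{hl})
$$ \int_{\R^d} r^{-2\alpha}G(\omega)|w|^2\ dx \leq \frac{\|G\|_{d/2\alpha}}{C_{d,\alpha}} \|(-\Delta)^{\alpha/2}w\|_{L^2(\R^d)}^2. $$
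Indeed, the best constant for a weight $\Phi$ is the norm of $\Phi^{1/2}(-\Delta)^{-\alpha}\Phi^{1/2}$ on $L^2(\R^d)$, which by \cite{bll} does not decrease when $\Phi$ is replaced by its symmetric decreasing rearrangement. The rearrangement of $r^{-2\alpha}G$ is $\|G\|_{d/2\alpha}\, r^{-2\alpha}$, so \eqref{hardy} applies. Since $d/2\alpha<4$, we need only show that $\sqrt d\, h_0/C_{d,\alpha} \to 0$.

Let $\Psi(t) := \log\frac{\Gamma(t+\alpha)}{\Gamma(t)}$, $t_0 := \frac{d-2\alpha}4$ and $t_1 := \frac{d+2-6\alpha}{4}$. Then
$$ \log (h_0/C_{d,\alpha}) = \Psi(t_0-t_1)+\Psi(t_0+t_1)-2\Psi(t_0). $$
On the interval $[t_0-t_1,t_0+t_1]$ we have $\Psi''(t) = \frac1{t+\alpha}-\frac1t+O(d^{-2}) \leq -c/d$ for some $c>0$. Also $t_1 \gtrsim d$, because $\theta<1/6$. So $h_0/C_{d,\alpha}$ is exponentially small in $d$. Thus $U$ is admissible, and Theorem \ref{large} follows from Theorem \ref{crit}.

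\begin{remark}
Together, the two theorems give blowup in some dimension for every $\alpha>1$ outside a bounded interval $(2,\alpha_0)$. We expect Theorem \ref{main} to hold for all $\alpha>1$, but we have not proved this. The reduction to Proposition \ref{profile} works for every $\alpha>1$. The difficulty is that for $\alpha>1+\sqrt3$ all the $\beta_k$ are less than $\alpha$, so that the kernel in \eqref{volt} changes sign even when $\lambda=0$.
\end{remark}

\end{document}
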